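\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts,amsmath}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\renewcommand{\a}{\mathfrak{a}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\f}{\mathbf{f}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\BB}{\mathsf{B}}
\newcommand{\AC}{\mathsf{C}}
\newcommand{\CC}{\mathsf{CC}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Ch}{\operatorname{SS}}
\newcommand{\core}{\operatorname{-mod}_{\rho^{-1}(0)}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
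\newtheorem{Lem}[Thm]{Lemma}
\numberwithin{equation}{section}
\title[Etingof conjecture: arbitrary quivers]{Etingof conjecture for quantized quiver varieties: arbitrary quivers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove the conjecture of Bezrukavnikov and Losev on the number of finite dimensional irreducible representations of quantized quiver varieties for all quivers without loops. We also solve the counting problem for quivers with loops. Both results come from a description, in terms of canonical bases, of the simple twisted equivariant D-modules with nilpotent singular support. For quivers without loops, this description also gives the dimensions of the finite dimensional irreducibles at every quantization parameter, and it proves Lusztig's microlocal characterization of his perverse sheaves.
\end{abstract}
\maketitle
\tableofcontents

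\section{Introduction}
\subsection{Quiver varieties and their quantizations}
Let $Q$ be a finite quiver with vertex set $Q_0$ and Tits form $(\cdot,\cdot)$. We write $\alpha_i$ for the coordinate vectors of $\Z^{Q_0}$. For $v,w\in\Z_{\geqslant0}^{Q_0}$ and spaces $V_i$ of dimension $v_i$, put
$$R=\bigoplus_{i\to j}\Hom(V_i,V_j)\oplus\bigoplus_{i}\Hom(V_i,\C^{w_i}),\qquad G=\prod_i\GL(V_i).$$
Let $\mu:T^*R\to\g^*$ be the moment map. A generic character $\theta\in\Z^{Q_0}$ of $G$ gives the smooth quiver variety $\M^\theta(v,w)=\mu^{-1}(0)^{\theta-ss}/G$. We denote its affinization morphism by $\rho$.

For $\lambda\in\C^{Q_0}$, viewed as a character of $\g$, set
$$\QQ_\lambda=D(R)/D(R)\{x_R-\langle\lambda,x\rangle\mid x\in\g\},\qquad \A^0_\lambda(v,w)=\QQ_\lambda^G.$$
The same reduction, done microlocally, produces a quantization $\A^\theta_\lambda(v,w)$ of $\M^\theta(v,w)$, with global sections $\A_\lambda(v,w)$. We study the category $\A^\theta_\lambda(v,w)\core$ of coherent modules supported on $\rho^{-1}(0)$. Call $\lambda$ {\it regular} if the derived global section functor is an equivalence. For such $\lambda$, the number of simples in this category is the number of finite dimensional irreducible $\A_\lambda(v,w)$-modules. See \cite{BL,Lo1} for these facts.

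\subsection{Counting result}
Suppose that $Q$ has no loops. Let $\g(Q)$ be its Kac-Moody algebra and $W(Q)$ the Weyl group. Let $L_\omega$ be the irreducible module with highest weight $\omega=\sum w_i\omega_i$, and put $\nu=\omega-\sum v_i\alpha_i$. Nakajima \cite{N} identified the middle homology of $\M^\theta(v,w)$ with $L_\omega[\nu]$. So characteristic cycles give a map from the complexified Grothendieck group,
$$\CC_\lambda:K_0(\A^\theta_\lambda(v,w)\core)\to L_\omega[\nu].$$
Let $\Phi_\lambda$ be the set of positive real roots $\beta$ with $\lambda\cdot\beta\in\Z$. Let $\a\subset\g(Q)$ be generated by the Cartan subalgebra and the root spaces for $\pm\Phi_\lambda$. Let $L^\a_\omega$ be the $\a$-submodule generated by the spaces $L_\omega[\sigma\omega]$, $\sigma\in W(Q)$.

\begin{Thm}\label{Thm:count}
For every quiver without loops, all $v,w,\lambda$ and every generic $\theta$, the map $\CC_\lambda$ is injective and its image is $L^\a_\omega[\nu]$. In particular, if $\lambda$ is regular, then $\A_\lambda(v,w)$ has exactly $\dim L^\a_\omega[\nu]$ finite dimensional irreducible representations.
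\end{Thm}

The description of the image is \cite[Conjecture 1.1]{BL}. Bezrukavnikov and Losev proved the inclusion $L_\omega^\a[\nu]\subset\operatorname{Im}\CC_\lambda$ for all $Q$. They proved the equality in finite type and in the affine case relevant to Etingof's conjecture on symplectic reflection algebras. Losev settled all affine quivers, see \cite[Theorem 1.5]{Lo1} and \cite[Theorem 3.12]{Lo2}. To our knowledge, the wild case was open. The injectivity of $\CC_\lambda$ is attributed in \cite{BL} to unpublished work of Baranovsky and Ginzburg, which we do not use. We count the simples directly, and use the inclusion above only to identify the image.

\subsection{Quivers with loops}\label{SS_loops}
Loops make $\A_\lambda(v,w)$ split off a Weyl algebra. To remove it, replace $\operatorname{End}(V_i)$ by $\mathfrak{sl}(V_i)$ for every loop in the definition of $R$, and denote the resulting reductions by $\bar\A^\theta_\lambda(v,w)$ and $\bar\A_\lambda(v,w)$. The counting problem for them is raised in \cite{BL}. For the Jordan quiver it is solved in \cite[Theorem 1.2]{Lo1}.

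Loops at vertices with $v_i\leqslant1$ now contribute nothing, so we delete them. Let $J$ be the set of vertices that still carry loops. Put $n_i=v_i$ for $i\in J$ and $n_i=1$ otherwise. Form a quiver $Q'$ by dropping all loops and replacing every other arrow $i\to j$ by $n_in_j$ arrows. We identify its simple roots with $\alpha'_i=n_i\alpha_i$. Then $v$ lies in the root lattice of $Q'$. Let $\omega'$ be the dominant weight of $\g(Q')$ with coordinates $n_iw_i$, and let $\nu'=\omega'-v$.

Let $W^\circ\subset W(Q')$ be generated by the $s_j$ with $j\notin J$. Let $\Phi_\lambda$ consist of the positive roots $\beta$ for which there is a vertex $i$ with at most one loop such that
\begin{equation}\label{eq:Phi}
\beta\in W^\circ\alpha'_i\quad\text{and}\quad\lambda\cdot\beta\text{ is an integer coprime to }n_i.
\end{equation}
Define $\a\subset\g(Q')$ from $\Phi_\lambda$ as before. Let $L^\a_{\omega'}$ be the $\a$-submodule generated by the $L_{\omega'}[\sigma\omega']$, $\sigma\in W^\circ$. For $J=\varnothing$ this is the previous definition.

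\begin{Thm}\label{Thm:loops}
For every quiver, all $v,w,\lambda$ and every generic $\theta$, the category $\bar\A^\theta_\lambda(v,w)\core$ has exactly $\dim L^\a_{\omega'}[\nu']$ simple objects. In particular, it is zero if some vertex with $v_i\geqslant2$ carries at least two loops.
\end{Thm}

\subsection{Canonical bases and dimensions}
In this subsection $Q$ has no loops. Let $\Pi_\lambda$ be the set of elements of $\Phi_\lambda$ that are not sums of two or more elements of $\Phi_\lambda$. The products $(\beta,\beta')$ of elements of $\Pi_\lambda$ form a generalized Cartan matrix. Let $\f_\lambda$ be the $\Z[t^{\pm1}]$-form of the corresponding algebra $\f$ of \cite{Lu4}, with $t$ inverse to the parameter used there. We denote its generators by $\ee_\beta$ and give $\ee_\beta$ the degree $\beta\in\Z^{Q_0}$.

Consider the simple $\lambda$-twisted equivariant D-modules with nilpotent singular support on the unframed representation spaces of $Q$. Let $\HH_\lambda$ be the free $\Z[t^{\pm1}]$-module that they span. Induction makes it an algebra, see Subsection \ref{SS_Hall}.

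\begin{Thm}\label{Thm:canon}
There is a graded algebra isomorphism $\f_\lambda\cong\HH_\lambda$ that takes the canonical basis to the basis of simple modules.
\end{Thm}

For $\lambda=0$, the generators are those of Lusztig's construction \cite{Lu3}. So every simple equivariant perverse sheaf with nilpotent singular support is a Lusztig sheaf. This was conjectured by Lusztig, see \cite[Conjecture 1.2]{H}. Hennecart \cite{H} proved it in affine type, and Webster \cite{W} derived it from the unpublished injectivity result mentioned above.

Let $Q^w$ be obtained from $Q$ by adding a vertex $\infty$ and $w_i$ arrows $i\to\infty$. Put $\tilde v=v+\alpha_\infty$, and extend $\lambda$ to $\tilde\lambda$ so that $\tilde\lambda\cdot\tilde v=0$. Let $\chi(\beta,\beta')=\sum_i\beta_i\beta'_i-\sum_{i\to j}\beta_i\beta'_j$ be the Euler form of $Q^w$.

\begin{Thm}\label{Thm:dim}
Let $\lambda$ be arbitrary. There is a unique linear function $\mathsf d$ on $\f_{\tilde\lambda}[\tilde v]|_{t=-1}$ whose value on $\ee_{\beta_1}\cdots\ee_{\beta_k}$ is the coefficient of $\prod_az_a^{\tilde\lambda\cdot\beta_a}$ in
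\begin{equation}\label{eq:series}
\prod_{a<b}(z_a/z_b)^{\chi(\beta_a,\beta_b)}(1-z_b/z_a)^{(\beta_a,\beta_b)},
\end{equation}
expanded in the $z_b/z_a$ with $a<b$. The finite dimensional irreducible $\A^0_\lambda(v,w)$-modules are in bijection with the canonical basis elements $b$ of degree $\tilde v$ with $\mathsf d(b)\neq0$. The module labeled by $b$ has dimension $\mathsf d(b)$.
\end{Thm}

This covers all the algebras $\A_\lambda(v,w)$: each is isomorphic to one with dominant $\nu$, and then $\A_\lambda=\A^0_\lambda$, see \cite[Section 1.1]{Lo1}. For non-regular $\lambda$ the theorem determines the number of irreducibles through the canonical basis, but we do not obtain a closed formula for it. For the Jordan quiver, the dimensions were found in \cite{EKLS}.

\subsection{Content of the paper}
We work with D-modules before Hamiltonian reduction, as in \cite{W}. Section \ref{S_prelim} recalls the reduction functor and the induction and restriction functors. In Section \ref{S_unst} we show that unstable simple modules come from induction. The method is modeled on Vogan's lowest $K$-types \cite{V}, and the result is close in spirit to the Morse decomposition of McGerty and Nevins \cite{MN}.

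Section \ref{S_prim} studies the modules that do not come from induction. Its main result, Proposition \ref{Prop:ineq}, rules them out for imaginary roots. It uses the homological duality that controls the long wall-crossing functor in \cite{BL}, but no crossings of individual walls. In Section \ref{S_canon} we prove Theorem \ref{Thm:canon}, together with a version for loops. Section \ref{S_count} contains the proofs of the other three theorems.

\section{Preliminaries}\label{S_prelim}
We introduce admissible modules, relate them to modules supported on $\rho^{-1}(0)$, and list the properties of induction and restriction that we need. Except in Subsection \ref{SS_red}, $G$ is any connected reductive group, $R$ is a finite dimensional $G$-module, and $\lambda$ is a character of $\g$.

\subsection{Admissible modules}
A $D(R)$-module with a compatible rational $G$-action is {\it $(G,\lambda)$-equivariant} if each $x\in\g$ acts as $x_R-\langle\lambda,x\rangle$. Adding a character of $G$ to $\lambda$ only twists the $G$-action. Such a module $M$ is {\it admissible} if it is finitely generated and every irreducible $G$-module has finite multiplicity in it. We write $M_\theta$ for the semiinvariants of weight $\theta$, and $\Ch(M)\subset\mu^{-1}(0)$ for the singular support with respect to the Bernstein filtration.

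\begin{Lem}\label{Lem:adm}
The following is true.
\begin{enumerate}
\item A finitely generated $(G,\lambda)$-equivariant module is admissible if and only if its singular support lies in the null cone of $T^*R$. Admissible modules are holonomic.
\item If $R^G\neq0$, then all admissible modules are zero.
\item A simple admissible module for $(G_1\times G_2,R_1\oplus R_2)$ is an exterior product of simple admissible modules.
\item For a finite dimensional $\A^0_\lambda$-module $Y$, all $\operatorname{Tor}_k^{\A^0_\lambda}(\QQ_\lambda,Y)$ are admissible. The map $M\mapsto M^G$ is a bijection from the simple admissible modules with $M^G\neq0$ to the finite dimensional irreducible $\A_\lambda^0$-modules.
\end{enumerate}
\end{Lem}
\begin{proof}
Isotypic components of $\gr M$ are finitely generated over $\C[T^*R]^G$, which gives the first claim of (1). By the Hilbert-Mumford criterion, the null cone is a finite union of sets $GI$ with $I$ an isotropic subspace. At a general point $y\in I\cap\mu^{-1}(0)$, the tangent space to $G(I\cap\mu^{-1}(0))$ lies in $(\g y+I)\cap(\g y)^\perp$. This space is isotropic because $\g y$ and $I$ are. So $M$ is holonomic.

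In (2), a nontrivial Weyl algebra acts on each finite dimensional isotypic component. In (3), a $G_2$-multiplicity space has finite $G_1$-multiplicities, so by (1) it contains a simple admissible $D(R_1)$-module $M_1$. Simplicity gives $M=M_1\otimes\Hom_{D(R_1)}(M_1,M)$. Finally, (4) holds because isotypic components of $\QQ_\lambda$ are finitely generated right $\A^0_\lambda$-modules, and $M\mapsto M^G$ is a quotient functor with right inverse $\QQ_\lambda\otimes_{\A^0_\lambda}\bullet$.
\end{proof}

Note that a module whose singular support for the order filtration lies in the null cone is admissible, by the same argument.

\subsection{Hamiltonian reduction}\label{SS_red}
Here $R$ is a framed representation space with traceless loops, and $\theta$ is generic. We use the following facts from \cite[Sections 5 and 6]{BPW} and \cite{BL}.
\begin{itemize}
\item[(a)] Reduction is a quotient functor $\pi^\theta$ from finitely generated $(G,\lambda)$-equivariant modules to coherent $\bar\A^\theta_\lambda$-modules. The support of $\pi^\theta M$ is $\Ch(M)^{\theta-ss}/G$.
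\item[(b)] Up to equivalence, this picture depends only on $\lambda$ modulo $\Z^{Q_0}$. After adding a large multiple of $\theta$ to $\lambda$, taking global sections is an equivalence of abelian categories.
\item[(c)] Wall-crossing functors are derived equivalences between the categories for different $\theta$, and they preserve the condition of being supported on $\rho^{-1}(0)$.
\end{itemize}

\begin{Lem}\label{Lem:red}
The functor $\pi^\theta$ identifies the simple admissible modules $M$ with $\Ch(M)^{\theta-ss}\neq\varnothing$ and the simples of $\bar\A^\theta_\lambda\core$. Their number is finite and independent of $\theta$. For $n\gg0$, all such $M$ satisfy $M_{n\theta}\neq0$.
\end{Lem}
\begin{proof}
Injectivity follows from (a). Shift $\lambda$ as in (b). A simple $\mathcal F$ supported on $\rho^{-1}(0)$ is then generated by the finite dimensional space $Y=\Gamma(\mathcal F)$. So it is a quotient of $\pi^\theta(\QQ_\lambda\otimes_{\A^0_\lambda}Y)$, and Lemma \ref{Lem:adm}(4) gives surjectivity. A filtered quantization of an affine Poisson variety with finitely many leaves has finitely many finite dimensional irreducibles \cite{ES}. This gives finiteness, and (c) gives independence of $\theta$. The last claim follows from the ampleness of $\mathcal O(\theta)$, applied to the sheaf defined by $\gr M$.
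\end{proof}

\subsection{Induction and restriction}
We work in the bounded $\lambda$-twisted equivariant derived category of holonomic D-modules, that is, on the stack $R/G$. All twistings are pulled back from $\operatorname{pt}/G$, so the usual functors and base change are available. The {\it constituents} of a complex are the composition factors of its cohomology. A complex is admissible if its constituents are.

Fix a maximal torus with Weyl group $W_G$. Identify the real cocharacter space with its dual by an invariant inner product. Let $U=R\oplus R^*\subset D(R)$. A real cocharacter $\xi$ splits $R$, $U$ and $\g$ into parts of negative, zero and positive weight. Let $L\subset P$ be the subgroups with Lie algebras $\g_0\subset\g_{\geqslant0}$, and let $\n=\g_{>0}$. Consider
$$R_0/L\xleftarrow{\ q\ }R_{\geqslant0}/P\xrightarrow{\ p\ }R/G,$$
and put $\Ind_\xi=p_*q^![-\dim q]$ and $\Res_\xi=q_*p^![-\dim q]$. Here $\dim q=\dim R_{>0}-\dim\n$. As in \cite{Lu4}, both functors are transitive, and $\Res_\xi$ is right adjoint to $\Ind_\xi$.

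We need explicit forms of these functors. For a module $N$, the complex $\Ind_\xi N$ is the direct image of a D-module under the projective morphism $G\times_PR_{\geqslant0}\to R$. Factoring this morphism through $G/P\times R$, we get
\begin{equation}\label{eq:Ind}
\Ind_\xi N=R\Gamma\big(G/P,\ \Omega^\bullet_{G/P}\otimes(G\times_P\tilde N)\big)[\dim\n].
\end{equation}
Here $\tilde N=D(R)\otimes_{D(R_0)\otimes S(U_{>0})}N\otimes\det R_{<0}$. As an $L$-module it is $N\otimes S(U_{<0})\otimes\det R_{<0}$. Next, up to a shift and a twist by a character of $L$,
\begin{equation}\label{eq:Res}
\Res_\xi M=C^\bullet(U_{>0},M),
\end{equation}
the Koszul complex of the commuting elements $U_{>0}\subset D(R)$. Since $\xi$ acts trivially on $R_0$, it acts on every $(L,\lambda)$-equivariant $D(R_0)$-module by one fixed scalar.

Mochizuki \cite[Section 19.4]{Mo} proved that projective direct images of semisimple holonomic algebraic D-modules have semisimple cohomology and satisfy the hard Lefschetz theorem. Apply this with an equivariant relatively ample bundle and use Deligne's splitting criterion. We see that, for simple $N$, the complex $\Ind_\xi N$ is a direct sum of shifted simple modules in the equivariant category, and that the multiplicities are symmetric in the shift. We call this the {\it decomposition theorem}.

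\begin{Lem}[Mackey formula]\label{Lem:Mackey}
For $\xi,\xi'$ with Levi subgroups $L,L'$, the complex $\Res_\xi\Ind_{\xi'}N$ is an iterated extension of the complexes
$$\Ind^{L}_{y\xi'}\Res^{yL'y^{-1}}_{\xi}(yN)[-e_{+-}-e_{-+}],\qquad y\in W_L\backslash W_G/W_{L'}.$$
Here $e_{ab}=\dim R_{ab}-\dim\g_{ab}$, and the subscripts record the signs of the weights of $\xi$ and $y\xi'$.
\end{Lem}
\begin{proof}
Apply base change and stratify the fiber product by the $P$-orbits on $G/P'$. The stratum of $y$ is $R_{\geqslant0,\geqslant0}/(P\cap yP'y^{-1})$. It maps to the fiber product that computes $\Ind^L_{y\xi'}\Res_\xi$, and the fibers of this map $\phi$ are quotients of $R_{++}$ by the unipotent group with Lie algebra $\g_{++}$. So $\phi_*\phi^!=[2e_{++}]$. The normalizing shifts are $-(2e_{++}+e_{+0}+e_{0+}+e_{+-}+e_{-+})$ for $\Res_\xi\Ind_{\xi'}$, and $-(e_{+0}+e_{0+})$ for $\Ind^L_{y\xi'}\Res_\xi$. The formula follows.
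\end{proof}

\section{Unstable modules}\label{S_unst}
In this section $G$ and $R$ are arbitrary. We attach a cone to an admissible module and study its behavior under induction and restriction. The result is Proposition \ref{Prop:unst}.

\subsection{Asymptotic cones}
For a complex $M$ of rational $G$-modules, let $\Sigma(M)$ be the $W_G$-stable set of weights that represent the infinitesimal characters of the irreducible $G$-modules in $H^*(M)$. Let $\AC(M)$ be its asymptotic cone, the set of limits of $\kappa_k/r_k$ with $\kappa_k\in\Sigma(M)$ and $r_k\to+\infty$. For admissible $M$, it is the union of the cones of the constituents. We write $\Sigma_L$ and $\AC_L$ when the group is $L$.

Let $\theta$ be a character of $G$. We call $M$ {\it $\theta$-unstable} if $\theta\notin\AC(M)$.

\begin{Lem}\label{Lem:cone}
An admissible module $M$ is $\theta$-unstable if and only if its singular support has no $\theta$-semistable points. This holds for both the Bernstein and the order filtration.
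\end{Lem}
\begin{proof}
Filter $\gr M$ equivariantly by torsion free modules over algebras $\C[Z]$, where the $Z$ are irreducible $G$-stable subvarieties whose union is the support. The highest weights of $\C[Z]$ form a finitely generated monoid. The highest weights of a subquotient lie in finitely many translates of this monoid and contain one translate. So $\theta\in\AC(M)$ if and only if some $\C[Z]$ contains a semiinvariant whose weight is a positive multiple of $\theta$.
\end{proof}

\begin{Lem}\label{Lem:Ind}
If $N$ is admissible, then so is $\Ind_\xi N$, and
$$\AC(\Ind_\xi N)\subset W_G\{\kappa\mid\langle\kappa,\xi\rangle\leqslant0\}.$$
\end{Lem}
\begin{proof}
We may assume that $N$ is a module. By (\ref{eq:Ind}) and the Borel-Weil-Bott theorem, every irreducible $G$-module in $H^*(\Ind_\xi N)$ comes from an irreducible $L$-module in $\bigwedge^\bullet\n\otimes\tilde N$ with the same infinitesimal character, up to a fixed shift. The $\xi$-weights of $\bigwedge^\bullet\n\otimes\tilde N$ are bounded above, and its $L$-multiplicities are finite. Both claims follow.
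\end{proof}

\subsection{Restriction}
Write $\delta(M)$ for the distance from $\theta$ to $\AC(M)$.

\begin{Lem}\label{Lem:Res}
Let $K$ be an admissible complex.
\begin{enumerate}
\item The complex $\Res_\xi K$ is admissible for every $\xi$.
\item If $\theta-\xi\in\AC(K)$ and $|\xi|=\delta(K)>0$, then $\theta-\xi\in\AC_L(\Res_\xi K)$.
\end{enumerate}
\end{Lem}
\begin{proof}
The Lie algebra $\mathfrak u=\n\ltimes U_{>0}$ acts on $K$, with $\n$ acting through $G$. Its cochain complex $C^\bullet(\mathfrak u,K)$ has two finite $L$-stable filtrations, with associated graded complexes
\begin{equation}\label{eq:two}
\textstyle\bigwedge^\bullet U_{>0}^*\otimes C^\bullet(\n,K)\qquad\text{and}\qquad\bigwedge^\bullet\n^*\otimes C^\bullet(U_{>0},K).
\end{equation}
To get them, filter by the degree in the first factor, and then by the $\xi$-weight in that factor. By Kostant's theorem, $\Sigma_L(C^\bullet(\n,K))=\Sigma(K)-\rho_\n$, where $\rho_\n$ is half the sum of the weights of $\n$.

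The first filtration shows that $H^*(\mathfrak u,K)$ has finite $L$-multiplicities. Now $H^*(U_{>0},K)$ has a single $\xi$-weight, and $\bigwedge^{>0}\n^*$ has negative weights. So the second filtration identifies $H^*(U_{>0},K)$ with one $\xi$-weight space of $H^*(\mathfrak u,K)$. This proves (1).

For (2), put $\zeta=\theta-\xi/2$. The point $\theta-\xi$ is the only point of $\AC(K)$ nearest to $\zeta$. Choose $r_k\to+\infty$ such that $\theta-\xi$ is a limit of points of $\Sigma(K)/r_k$. Let $\kappa_k\in\Sigma(K)$ be nearest to $r_k\zeta$. Then $\kappa_k/r_k\to\theta-\xi$. For any weight $\epsilon$ of $\bigwedge^{>0}U_{>0}$ we have
$$|\kappa_k+\epsilon-r_k\zeta|^2-|\kappa_k-r_k\zeta|^2=-r_k\langle\xi,\epsilon\rangle+o(r_k).$$
This is negative for large $k$, so $\kappa_k+\epsilon\notin\Sigma(K)$.

Therefore the infinitesimal character $\kappa_k-\rho_\n$ occurs in the cohomology of the first complex in (\ref{eq:two}) only in the term $\bigwedge^0U_{>0}^*$. Hence it occurs in $H^*(\mathfrak u,K)$. By the second filtration and (\ref{eq:Res}), the distance from $\kappa_k$ to $\Sigma_L(\Res_\xi K)$ is bounded independently of $k$. This proves (2).
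\end{proof}

\subsection{Unstable simples come from induction}
\begin{Prop}\label{Prop:unst}
Let $M$ be a simple $\theta$-unstable admissible module. There are $\xi$ with $\langle\xi,\theta\rangle>0$ and a simple admissible $D(R_0)$-module $N$ such that $\Ind_\xi N$ is the direct sum of one shift of $M$ and of shifts of simple modules $M'$ with $\delta(M')>\delta(M)$.
\end{Prop}
\begin{proof}
Let $\theta-\xi$ be a point of $\AC(M)$ nearest to $\theta$, and put $\delta=\delta(M)=|\xi|$. Since $\AC(M)$ is a cone, $\langle\theta,\xi\rangle=\delta^2$. We drop the subscript $\xi$ from the functors.

{\it Step 1}. The half-space $\langle\kappa,\xi\rangle\leqslant0$ is at distance $\delta$ from $\theta$, and its only nearest point is $\theta-\xi$. So, by Lemma \ref{Lem:Ind} and $W_G$-invariance, every constituent $M'$ of an induced complex has $\delta(M')\geqslant\delta$. Equality forces $\theta-\xi\in\AC(M')$.

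{\it Step 2}. For an admissible complex $N$ on $R_0$, let $\ell(N)$ be the number of its constituents whose cone $\AC_L$ contains $\theta-\xi$. We claim that
\begin{equation}\label{eq:ell}
\ell(\Res\Ind N)\leqslant\ell(N).
\end{equation}
In Lemma \ref{Lem:Mackey}, the term of the trivial double coset is $N$. Any other term is induced inside $L$ along some $y\xi\neq\xi$. The point $\theta-\xi$ is $W_L$-invariant, and $\langle\theta-\xi,y\xi\rangle=|\xi|^2-\langle\xi,y\xi\rangle>0$. So such a term has $\ell=0$ by Lemma \ref{Lem:Ind}, and (\ref{eq:ell}) follows.

{\it Step 3}. Let $K$ be the cone of the counit $\Ind\Res M\to M$. The counit becomes split surjective after applying $\Res$. Hence
$$\Res\Ind\Res M\cong\Res M\oplus\Res K[-1],$$
and (\ref{eq:ell}) gives $\ell(\Res K)=0$. By Step 1, $\delta(K)\geqslant\delta$. If $M$ were a constituent of $K$, then Lemma \ref{Lem:Res} would give $\ell(\Res K)>0$. So $M$ is a constituent of $\Ind\Res M$, and hence of $\Ind N$ for some simple admissible $N$.

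{\it Step 4}. By the decomposition theorem, $\Ind N$ is a sum of shifted simples. Each summand $M'$ with $\delta(M')=\delta$ has $\ell(\Res M')\geqslant1$, by Step 1 and Lemma \ref{Lem:Res}. Since $\ell(\Res\Ind N)\leqslant\ell(N)\leqslant1$, there is only one such summand.
\end{proof}

\section{Primitive modules}\label{S_prim}
We return to quivers and define the algebra $\HH_\lambda$. Then we prove three results about the simple modules that do not occur in products: invariance under reflections, a constraint at integral vertices, and a dimension inequality.

\subsection{The algebra $\HH_\lambda$}\label{SS_Hall}
Let $Q$ be any quiver and $J$ its set of vertices with loops. Fix $n_i\geqslant2$ for $i\in J$, and put $n_i=1$ otherwise. A dimension vector $\gamma$ is {\it allowed} if $\gamma_i\in\{0,n_i\}$ for all $i\in J$. For allowed $\gamma$, let $R_\gamma$ be the unframed representation space with traceless loops, and let $G_\gamma$ be the group acting on it. Let $\BB_\gamma$ be the set of simple admissible modules on $R_\gamma$. Let $\HH_\lambda[\gamma]$ be the free $\Z[t^{\pm1}]$-module on $\BB_\gamma$, where $t$ stands for the shift $[-1]$.

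The eigenspaces of a cocharacter $\xi$, ordered by decreasing eigenvalue, give a decomposition $\gamma=\gamma^1+\dots+\gamma^k$. If some $\gamma^a$ is not allowed, then $R_0^L\neq0$, and $R_0$ carries no nonzero admissible modules. Otherwise $R_0=\prod R_{\gamma^a}$, and we write
$$M_1*\dots*M_k=\Ind_\xi(M_1\boxtimes\dots\boxtimes M_k).$$
By the decomposition theorem, this makes $\HH_\lambda=\bigoplus_\gamma\HH_\lambda[\gamma]$ an associative algebra. Products whose degree is not allowed are set to zero. The involution $t\mapsto t^{-1}$ that fixes the simples is multiplicative. We call $M\in\BB_\gamma$, $\gamma\neq0$, {\it primitive} if it does not occur in a product of two simples of nonzero degrees.

Reversing an arrow amounts to a Fourier transform. It preserves $D(R)$, $U$ and the $G$-action, and it changes $x\mapsto x_R$ by an integral character. So, by (\ref{eq:Ind}), the algebra $\HH_\lambda$ with its basis does not depend on the orientation.

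Framed spaces are a special case. Indeed, $(G,\lambda)$-equivariant modules on the framed space of dimension $v$ are the same as $(G_{\tilde v},\tilde\lambda)$-equivariant modules on the space $R_{\tilde v}$ for $Q^w$. The stability condition $\theta=(1,\dots,1)$ extends to $\tilde\theta$ with $\tilde\theta\cdot\tilde v=0$. For $0\neq\gamma'\leqslant\tilde v$, we have $\tilde\theta\cdot\gamma'>0$ if and only if $\gamma'_\infty=0$.

\begin{Cor}\label{Cor:unst}
Let $\theta\cdot\gamma=0$. A module $M\in\BB_\gamma$ is $\theta$-unstable if and only if it occurs in a product $M'*M''$ of simples with $\theta\cdot\deg M'>0$. If $\BB_\gamma$ is finite, then the $\theta$-unstable simples form a basis of
$$\sum_{\theta\cdot\gamma'>0}\HH_\lambda[\gamma']*\HH_\lambda[\gamma-\gamma'].$$
\end{Cor}
\begin{proof}
Constituents of such products are unstable by Lemma \ref{Lem:Ind}. Conversely, take $\xi$ and $N$ from Proposition \ref{Prop:unst}. Since $\langle\xi,\theta\rangle>0$, some partial sum $\gamma^1+\dots+\gamma^a$ has positive product with $\theta$. By Lemma \ref{Lem:adm}(3) and associativity, the class of $\Ind_\xi N$ lies in the displayed sum. This gives the first claim. The second follows by descending induction on $\delta(M)$.
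\end{proof}

\subsection{Reflections}
For $j\notin J$, put $s_j\gamma=\gamma-(\gamma,\alpha_j)\alpha_j$, and define $s_j\lambda$ by $s_j\lambda\cdot s_j\gamma=\lambda\cdot\gamma$. Orient the quiver so that $j$ is a source, and set $\tilde V=\bigoplus_{j\to k}V_k$. Then $R_\gamma=\Hom(V_j,\tilde V)\oplus\underline R$. Let $R^\circ_\gamma$ be the open subset where $V_j\to\tilde V$ is injective.

The next lemma is a form of the Bernstein-Gelfand-Ponomarev reflection. Compare with the quantum LMN isomorphisms of \cite{BL}.

\begin{Lem}\label{Lem:refl}
Let $j\notin J$ and $\lambda_j\notin\Z$. There is an algebra isomorphism $\HH_\lambda\cong\HH_{s_j\lambda}$ that acts on degrees by $s_j$. It matches the simples and the $\Ext$ groups between them.
\end{Lem}
\begin{proof}
Stratify the complement of $R_\gamma^\circ$ by the rank of $V_j\to\tilde V$. Each stratum is induced from the locus of maps with a fixed nonzero kernel. Rescaling a line in this kernel gives a subgroup $\C^\times\subset\GL(V_j)$ that acts trivially on the locus. It would have to act on an equivariant module with weight $-\lambda_j\notin\Z$. So no nonzero equivariant module is supported on the complement. Thus restriction to $R^\circ_\gamma$ is an equivalence of abelian and of derived categories. The same holds for the surjective locus when $j$ is a sink.

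Passing to $V'_j=\tilde V/V_j$ identifies $R^\circ_\gamma/G_\gamma$ with the surjective locus for $s_j\gamma$, in the quiver where $j$ is a sink. The isomorphism $\det V_j\otimes\det V'_j\cong\det\tilde V$ turns the twisting $\lambda$ into $s_j\lambda$. The resulting equivalence preserves finite generation. It also preserves admissibility, because a finitely generated $M$ is admissible if and only if $\dim\Hom(N,M)<\infty$ for all finitely generated equivariant $N$.

Finally, $*$ is defined by the stack of short exact sequences. Only the open substack where both end terms lie in the injective locus contributes. By the snake lemma, the reflection identifies it with the corresponding substack for the surjective locus. So the equivalence respects $*$.
\end{proof}

\subsection{Integral vertices}
\begin{Lem}\label{Lem:int}
Let $M\in\BB_\gamma$ be primitive, and let $j\notin J$ satisfy $\lambda_j\in\Z$ and $(\gamma,\alpha_j)>0$. Then $\gamma=\alpha_j$.
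\end{Lem}
\begin{proof}
We may assume that $\lambda_j=0$. If $\gamma=n\alpha_j$, then $R_\gamma=0$. The only simple module then occurs in the $n$th power of the simple of degree $\alpha_j$, so $n=1$. Assume now that $\gamma$ is not a multiple of $\alpha_j$. Put $E=\Hom(V_j,\tilde V)$ and $c=\dim\tilde V-\gamma_j$. The hypothesis says that $c<\gamma_j$. In this proof a subscript $n$ denotes the $\GL(V_j)$-semiinvariants of weight $\det^n$.

{\it Step 1}. The support of $M$ meets $R^\circ_\gamma$. Otherwise every point of the singular support (for the order filtration) has a subrepresentation of dimension $\alpha_j$. Then $M$ is $\theta$-unstable whenever $\theta\cdot\gamma=0<\theta_j$, contrary to Corollary \ref{Cor:unst}. So $c\geqslant0$, and $M$ gives a nonzero sheaf on $\operatorname{Gr}\times\underline R$, where $\operatorname{Gr}$ is the Grassmannian of $\gamma_j$-planes in $\tilde V$. Hence $M_n\neq0$ for $n\gg0$. The same argument for the Fourier transform along $E$ gives $M_{-n}\neq0$ for $n\gg0$. Fix such an $n>c$.

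{\it Step 2}. Since $M$ is simple, $D(R_\gamma)_{\mp2n}M_{\pm n}=M_{\mp n}$. So some element $a\in D(E)_{2n}D(E)_{-2n}$ acts nontrivially on $M_n$. The module $M$ embeds into its sections over $R^\circ_\gamma$. Therefore $a$ acts through a nonzero differential operator $\bar a$ in the $n$th power of the Pl\"ucker bundle on $\operatorname{Gr}$. Choose $V_0\in\operatorname{Gr}$ such that the principal symbol of $\bar a$ is nonzero on $T^*_{V_0}\operatorname{Gr}$.

{\it Step 3}. Let $\Delta$ be the $D(E)$-module of $\delta$-functions on $\Hom(V_j,V_0)$. As a $\GL(V_j)$-module,
$$\Delta=S(V_j\otimes V_0^*)\otimes S(V_j^*\otimes\C^c)\otimes{\det}^{-c}.$$
The vector $\det^{n+c}\otimes1\otimes1\in\Delta_n$ gives the $\delta$-function at $V_0\in\operatorname{Gr}$, which is not killed by $\bar a$. On the other hand, $\Delta_{-n}=0$. Indeed, $S(V_j\otimes\C^c)$ involves only partitions with at most $c<\gamma_j$ rows, so it contains no polynomial module multiplied by $\det^{n-c}$. Hence $a\Delta_n\subset D(E)_{2n}\Delta_{-n}=0$, a contradiction.
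\end{proof}

\subsection{The dimension inequality}
\begin{Prop}\label{Prop:ineq}
If $\BB_\gamma$ contains a primitive module, then $\dim R_\gamma<\dim G_\gamma$.
\end{Prop}
\begin{proof}
Let $F\in\BB_\gamma$ be primitive. The idea is to add a large framing and to compute one homological shift in two ways. Choose $w$ with all $w_i$ large, and put
$$G=G_\gamma,\quad E=\bigoplus_i\Hom(V_i,\C^{w_i}),\quad R=R_\gamma\oplus E,\quad D=D(R).$$
Set $e=\dim E$ and $d=\dim R-\dim G$. We have to show that $d<e$.

{\it Step 1}. We claim that $\mu$ is flat and that $\C[\mu^{-1}(0)]^G$ is Cohen-Macaulay of dimension $2d$. The vector $\tilde\gamma=\gamma+\alpha_\infty$ lies in the fundamental region of $Q^w$, so it is a root. Put $p(\beta)=1-(\beta,\beta)/2$. Write $\tilde\gamma$ as a sum of two or more positive roots $\beta^a$, one of which is $\gamma^0+\alpha_\infty$. Then $p(\tilde\gamma)-\sum p(\beta^a)$ equals $w\cdot(\gamma-\gamma^0)$ plus a term independent of $w$. So it is positive.

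By \cite[Theorem 1.2]{CB1}, $\mu^{-1}(0)$ is then a reduced and irreducible complete intersection of the expected dimension, and its general point is a simple representation. Its quotient by $G$ is normal by \cite{CB2}, and the smooth quiver variety is a symplectic resolution of this quotient. So the quotient has rational singularities, and the claim follows.

{\it Step 2}. Let $\theta=(1,\dots,1)$. Consider the simple admissible $D$-modules
$$F^+=F\boxtimes\C[E],\qquad F^-=F\boxtimes\delta_0,$$
where $\delta_0$ is the module of $\delta$-functions at $0\in E$. Let $\Psi=C^\bullet(E,\bullet)$ be the Koszul complex of the constant vector fields along $E$, placed in degrees $0,\dots,e$. This is the restriction functor for the decomposition $\tilde\gamma=\alpha_\infty+\gamma$. We have
\begin{equation}\label{eq:Psi}
\Psi(F^+)=F,\qquad\Psi(F'\boxtimes\delta_0)=F'[-e]\quad(F'\in\BB_\gamma).
\end{equation}
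Let $\mathbb D=\Ext_D^{\dim R}(\bullet,D)$, an exact functor on holonomic modules. Let $\QQ=\QQ_{\lambda+n\theta}\otimes\C_{n\theta}$. This $(G,\lambda)$-equivariant module represents the functor $M\mapsto M_{n\theta}$. For $n\gg0$ the following holds.
\begin{itemize}
\item[(i)] Every simple admissible $D$-module $M$ with $M_{n\theta}=0$ is $\theta$-unstable.
\item[(ii)] $F^+_{n\theta}\neq0$ and $(\mathbb DF^-)_{-n\theta}\neq0$.
\item[(iii)] $\Psi(\QQ)=0$.
\end{itemize}
Here (i) follows from Lemmas \ref{Lem:red} and \ref{Lem:cone}. For (ii), note that $\C[E]$ contains all irreducible polynomial $G$-modules, while $\mathbb D\delta_0$ contains their duals up to a fixed twist.

Let us prove (iii). Since $\mu$ is flat, $\QQ$ has the Koszul resolution $D\otimes\bigwedge^\bullet\g\otimes\C_{n\theta}$. The scalar subgroup $\C^\times\subset G$ has nonnegative weights on $H^*\Psi(D)=(D/ED)\otimes\det E^*$. So its weights on $H^*\Psi(\QQ)$ are at least $n\sum\gamma_i$. But it acts on $(G,\lambda)$-equivariant $D(R_\gamma)$-modules with the fixed weight $-\lambda\cdot\gamma$. This gives (iii). Fix $n$ satisfying (i)--(iii).

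{\it Step 3}. Put $A=\QQ_{n\theta}$ and $Y=F^+_{n\theta}$, a finite dimensional $A$-module. Take a resolution $Y_\bullet\to Y$ by finitely generated free modules, and set $\mathcal P=\QQ\otimes_AY_\bullet$. The cohomology modules of $\mathcal P$ are admissible by Lemma \ref{Lem:adm}(4). Complete the natural map to a triangle $K\to\mathcal P\to F^+$.

The map $\mathcal P\to F^+$ is a quasi-isomorphism on semiinvariants of weight $n\theta$. So all constituents of $K$ are $\theta$-unstable by (i). Moreover, $\Psi(\mathcal P)=0$ by (iii), and hence $\Psi(K)=F[-1]$.

{\it Step 4}. We claim that $F^-$ is a constituent of $H^{1-e}(\mathcal P)$. By Step 3, there are an integer $a$ and a composition factor $M$ of $H^{1-a}(K)$ such that $F$ occurs in $H^a\Psi(M)$. By Corollary \ref{Cor:unst} and the decomposition theorem, a shift of $M$ is a summand of $M'*M''$, where $M'$ has nonzero degree $\gamma'\leqslant\gamma$.

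The Mackey formula for $\Psi(M'*M'')$ has only one term, which is a shift of $M'*\Psi(M'')$. Since $F$ is primitive, this forces $\gamma'=\gamma$. So $M=M'\boxtimes\delta_0$. Now (\ref{eq:Psi}) gives $M=F^-$ and $a=e$. As $e>1$, we have $H^{1-e}(K)=H^{1-e}(\mathcal P)$, and the claim follows.

{\it Step 5}. We compute $R\Hom_D(\mathcal P,D)$ with its $G$-action. The cohomology of $\mathcal P$ is holonomic, so
$$\Ext_D^{\dim R+k}(\mathcal P,D)=\mathbb DH^{-k}(\mathcal P).$$
The Koszul resolution shows that $R\Hom_D(\QQ,D)$ is concentrated in degree $\dim G$. It is equal there to $(D/\{x_R-\langle\lambda+n\theta,x\rangle\}D)\otimes\C_{-n\theta}$, whose semiinvariants of weight $-n\theta$ form the regular $A$-bimodule. Therefore
$$\Ext_D^{\dim G+k}(\mathcal P,D)_{-n\theta}=\Ext_A^k(Y,A).$$
Comparing the two formulas, we get
$$\Ext_A^{d+e-1}(Y,A)=\big(\mathbb DH^{1-e}(\mathcal P)\big)_{-n\theta}.$$
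The right hand side is nonzero by Step 4 and (ii).

On the other hand, $\gr A=\C[\mu^{-1}(0)]^G$ has depth $2d$ at the origin by Step 1, and $\gr Y$ is supported at the origin. So $\Ext^k_{\gr A}(\gr Y,\gr A)$, and with it $\Ext_A^k(Y,A)$, vanishes for $k<2d$. We conclude that $d+e-1\geqslant2d$.
\end{proof}

\section{Canonical bases}\label{S_canon}
In this section we classify the primitive modules and determine $\HH_\lambda$. We keep the setting of Subsection \ref{SS_Hall}, and define $Q'$, $W^\circ$ and $\Phi_\lambda$ as in Subsection \ref{SS_loops}.

\subsection{Roots}
Let $(\cdot,\cdot)'$ be the Tits form of $Q'$. It agrees with $(\cdot,\cdot)$ on pairs of vectors that do not involve a common vertex of $J$. Let $\Pi_\lambda$ be the set of elements of $\Phi_\lambda$ that are not sums of two or more elements of $\Phi_\lambda$. Let $W_\lambda$ be generated by the reflections $s_\beta$ for those $\beta\in\Pi_\lambda$ that are supported outside $J$.

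Roots have connected support. So, if $\beta=\alpha'_i+n_iu$ is a positive root of $Q'$, where $u\neq0$ is supported outside $J\cup\{i\}$, then
\begin{equation}\label{eq:star}
(\beta,\alpha'_i)'\leqslant2-n_i^2.
\end{equation}
In particular, distinct elements of $W^\circ\alpha'_i$ with $i\in J$ have negative product.

\begin{Lem}\label{Lem:roots}
The following is true.
\begin{enumerate}
\item If $j\notin J$ and $\lambda_j\notin\Z$, then $s_j\Phi_\lambda=\Phi_{s_j\lambda}$ and $s_j\Pi_\lambda=\Pi_{s_j\lambda}$. A sequence of such reflections takes any element of $\Pi_\lambda$ to some $\alpha'_i$.
\item $(\beta,\beta')'\leqslant0$ for distinct $\beta,\beta'\in\Pi_\lambda$.
\item Every element of $\Phi_\lambda$ is $W_\lambda$-conjugate to an element of $\Pi_\lambda$.
\end{enumerate}
\end{Lem}
\begin{proof}
The first claim of (1) holds because $\alpha_j\notin\Phi_\lambda$. If instead $\lambda_j\in\Z$, then $s_j$ permutes $\Phi_\lambda\setminus\{\alpha_j\}$; here we use that $n_i$ divides $(\beta,\alpha_j)$ for $\beta\in W^\circ\alpha_i'$. Consequently,
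\begin{equation}\label{eq:neg}
(\beta,\alpha_j)\leqslant0\quad\text{if }\lambda_j\in\Z\text{ and }\beta\in\Pi_\lambda\setminus\{\alpha_j\},
\end{equation}
since otherwise $\beta=s_j\beta+(\beta,\alpha_j)\alpha_j$ would decompose. Now let $\beta\in\Pi_\lambda$ be different from all $\alpha'_i$. As $(\beta,\beta)'=2$, some $j$ in its support has $(\beta,\alpha'_j)'>0$. By (\ref{eq:star}) and (\ref{eq:neg}), $j\notin J$ and $\lambda_j\notin\Z$. Induction on the height proves (1).

In (2) we may assume that $\beta'=\alpha'_i$. If $i\notin J$, apply (\ref{eq:neg}). If $i\in J$, then either $\beta$ does not involve $i$, or (\ref{eq:star}) applies.

For (3), write $\beta\in\Phi_\lambda\setminus\Pi_\lambda$ as a sum of elements of $\Pi_\lambda$. Some summand $\beta'$ has $(\beta,\beta')'>0$, and it is supported outside $J$ by (\ref{eq:star}). By (1), the reflection $s_{\beta'}$ permutes $\Phi_\lambda\setminus\{\beta'\}$. It lowers the height of $\beta$, and we finish by induction.
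\end{proof}

So we can define $\f_\lambda$ from the Cartan matrix $((\beta,\beta')')_{\beta,\beta'\in\Pi_\lambda}$. The set $\Pi_\lambda$ may be infinite, but only finitely many generators matter in each degree.

\subsection{Classification of primitive modules}
\begin{Prop}\label{Prop:prim}
The following is true.
\begin{enumerate}
\item For $\beta\in\Pi_\lambda$, the set $\BB_\beta$ has a single element $C_\beta$, and $\Ext^*(C_\beta,C_\beta)=\C[u]$ with $\deg u=2$.
\item If $\beta\in\Pi_\lambda$ is supported outside $J$, then $\BB_{n\beta}$ has a single element $C_\beta^{(n)}$, and $C_\beta^{*n}=[n]!\,C_\beta^{(n)}$.
\item Every simple occurs in a product $C_{\beta_1}*\dots*C_{\beta_k}$. In particular, all $\BB_\gamma$ are finite.
\item $\Res_\xi C_\beta=0$ unless $\xi$ is scalar.
\end{enumerate}
\end{Prop}
\begin{proof}
{\it Step 1}. Consider dimension vectors supported at one vertex $i$ with at most one loop. If $i\notin J$, then the representation space is a point. There is one simple of degree $n\alpha_i$, $n>0$, if $\lambda_i\in\Z$, and none otherwise. The formulas in (1) and (2) then follow from the cohomology of $B\C^\times$ and of the flag variety.

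Let $i$ carry one loop and put $n=n_i$. We deal with $\operatorname{SL}_n$-equivariant modules on $\mathfrak{sl}_n$ whose central character is given by the integer $n\lambda_i$. A homogeneous invariant polynomial of positive degree shifts the eigenvalues of the Euler field. So it acts nilpotently on each finite dimensional isotypic component. Thus an admissible module and its Fourier transform are supported on the nilpotent cone. Conversely, these two conditions put the singular support in the variety of commuting nilpotent pairs, and so imply admissibility.

The simple modules with this property are the cuspidal ones \cite{Lu2,Mi}. By \cite[10.3]{Lu1}, there is exactly one for each faithful central character, and there are no others. It is the clean extension of a rank one local system on the regular orbit. The stabilizer of a regular nilpotent element in $\GL_n$ is the product of $\C^\times$ and a unipotent group, so the $\Ext$ algebra is $\C[u]$.

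In both cases, $\BB_{\alpha'_i}$ is nonempty exactly when $\alpha'_i\in\Pi_\lambda$. Lemmas \ref{Lem:refl} and \ref{Lem:roots}(1) now give (1) and (2).

{\it Step 2}. We show that the degree $\gamma$ of a primitive module lies in $\Pi_\lambda$. We use induction on the height, for all $\lambda$ at once. Suppose that $(\gamma,\alpha_j)>0$ for some $j\notin J$. If $\lambda_j\in\Z$, then $\gamma=\alpha_j$ by Lemma \ref{Lem:int}. If $\lambda_j\notin\Z$, we apply Lemma \ref{Lem:refl} and the inductive assumption.

So let $(\gamma,\alpha_j)\leqslant0$ for all $j\notin J$. The support of $\gamma$ is connected, by Lemma \ref{Lem:adm}(3). For $i\in J$ in the support, let $g_i$ be the number of loops at $i$. Let $m_i$ be the sum of the $\gamma_k$ over all edges joining $i$ to a vertex $k\neq i$. Then
$$\dim R_\gamma-\dim G_\gamma=-\sum_{j\notin J}\frac{\gamma_j(\gamma,\alpha_j)}2+\sum_{i\in J,\ \gamma_i\neq0}\Big((g_i-1)(n_i^2-1)+\frac{n_im_i}2-1\Big).$$
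The left hand side is negative by Proposition \ref{Prop:ineq}. Since $n_i\geqslant2$, this forces $g_i=1$ and $m_i=0$ for some $i$. Then $\gamma=\alpha'_i$, and Step 1 applies.

{\it Step 3}. By Step 2 and (1), every primitive module is some $C_\beta$. So (3) follows by induction on the degree. If $\Res_\xi C_\beta\neq0$, then every part of the corresponding decomposition of $\beta$ carries an admissible module. By (3), every part is a sum of elements of $\Pi_\lambda$. Hence there is only one part, which proves (4).
\end{proof}

\subsection{Proof of Theorem \ref{Thm:canon}}
We prove the following more general statement.

\begin{Thm}\label{Thm:gen}
The assignment $\ee_\beta\mapsto C_\beta$ defines an algebra homomorphism $\f_\lambda\to\HH_\lambda$. In every allowed degree it is an isomorphism and takes the canonical basis to $\BB_\gamma$.
\end{Thm}
\begin{proof}
{\it Step 1}. We show by induction on the degree that the $C_\beta$ and their divided powers generate $\HH_\lambda$ over $\Z[t^{\pm1}]$. Let $M\in\BB_\gamma$ occur in $C_{\beta_1}*\dots*C_{\beta_k}$. If all $\beta_a$ are proportional to $\gamma$, then they coincide, and $M$ is $C_\beta$ or a divided power of it. Otherwise some partial sum $\gamma'$ is not proportional to $\gamma$. Choose $\theta$ with $\theta\cdot\gamma=0<\theta\cdot\gamma'$. By Corollary \ref{Cor:unst}, $M$ is $\theta$-unstable, and so it is a $\Z[t^{\pm1}]$-combination of products of simples of smaller degrees.

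{\it Step 2}. Define a bilinear form on $\HH_\lambda[\gamma]$ by setting, for simple $M$ and $M'$,
$$(M,M')=\sum_k\dim\Ext^k(M,M')\,t^k\in\delta_{M,M'}+t\Z[[t]].$$
It is nondegenerate. The classes of products of the $C_\beta$ are invariant under $t\mapsto t^{-1}$. So the form on them is also the graded dimension of $\Ext^*$.

We compute $\Ext^*(C_{\beta_1}*\dots*C_{\beta_k},C_{\beta'_1}*\dots*C_{\beta'_l})$ by adjunction and Lemma \ref{Lem:Mackey}. The Mackey terms correspond to matrices of dimension vectors with row sums $\beta_a$ and column sums $\beta'_b$. By Proposition \ref{Prop:prim}(4), a nonzero term has one nonzero entry in each column. Since $\beta_a$ does not decompose, it also has one in each row. So $k=l$, and the nonzero terms correspond to the permutations $\sigma$ with $\beta'_{\sigma(a)}=\beta_a$. The term of $\sigma$ is $(C_{\beta_1}\boxtimes\dots\boxtimes C_{\beta_k})[m_\sigma]$, where
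$$m_\sigma=\sum_{a<b,\ \sigma(a)>\sigma(b)}(\beta_a,\beta_b)'.$$
The parity of $m_\sigma$ depends only on the two sequences of roots, and $\Ext^*(C_\beta,C_\beta)$ is even. So all connecting homomorphisms vanish, and the form equals
$$(1-t^2)^{-k}\sum_\sigma t^{-m_\sigma}.$$
This is Lusztig's form on the free algebra generated by the $\ee_\beta$, and $\f$ is by definition the quotient by its radical \cite[1.2]{Lu4}. Together with Step 1 and nondegeneracy, this gives the homomorphism and the isomorphisms $\f_\lambda[\gamma]\cong\HH_\lambda[\gamma]$.

{\it Step 3}. A simple $M$ lies in the integral form, is bar-invariant, and satisfies $(M,M)\in1+t\Z[[t]]$. By \cite[Theorem 14.2.3]{Lu4}, it is a canonical basis element up to sign. Monomials have nonnegative coefficients in $\BB_\gamma$. They also have nonnegative coefficients in the canonical basis, by \cite[Theorem 14.4.13]{Lu4}. Since $M$ occurs in some monomial, the sign is $+$.
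\end{proof}

\section{Counting and dimensions}\label{S_count}
We apply Theorem \ref{Thm:gen} to the quiver $Q^w$, the parameter $\tilde\lambda$ and the degree $\tilde v$. First we count the simples that are not unstable. Then we compute the $G$-invariants in all simples.

\subsection{Proof of Theorems \ref{Thm:count} and \ref{Thm:loops}}
By Lemma \ref{Lem:red}, it is enough to count the simples for $\theta=(1,\dots,1)$. In this subsection the algebras $\f$ are taken over $\Q(t)$. By Lemmas \ref{Lem:red} and \ref{Lem:cone}, Corollary \ref{Cor:unst} and Theorem \ref{Thm:gen}, the number of simples is the dimension of the degree $\tilde v$ part of
\begin{equation}\label{eq:quot}
\f_{\tilde\lambda}\Big/\sum_{\beta\in\Pi_{\tilde\lambda},\ \beta_\infty=0}\ee_\beta\f_{\tilde\lambda}.
\end{equation}

{\it Step 1}. We describe the generators that matter. Lowering the height by reflections, we see that the elements of $\Phi_{\tilde\lambda}$ with $\beta_\infty=0$ form $\Phi_\lambda$. Likewise for $\Pi$.

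Let $\eta\in\Phi_{\tilde\lambda}$ have $\eta_\infty=1$. It is not divisible by any $n_i\geqslant2$, so it is supported outside $J$. If $\eta\neq\alpha_\infty$, then $(\eta,\alpha_\infty)\leqslant1$ by (\ref{eq:star}), so some $s_j$ with $j\neq\infty$ lowers its height. Thus $\eta=\sigma\alpha_\infty$ for some $\sigma\in W^\circ$. Put $\omega_\eta=\sigma\omega'$. Then
$$\eta=\alpha_\infty+\omega'-\omega_\eta,\qquad\langle\omega_\eta,\beta^\vee\rangle=-(\eta,\beta)'\quad(\beta\in\Pi_\lambda).$$
The weights $\omega_\eta$ obtained in this way are exactly the $\kappa\in W^\circ\omega'$ with $\lambda\cdot(\kappa-\nu')\in\Z$.

Let $\Xi$ be the set of $\eta\in\Pi_{\tilde\lambda}$ with $\eta_\infty=1$. Every $\eta$ as above is $W_\lambda$-conjugate to an element of $\Xi$. Indeed, if $\eta\notin\Xi$, write $\eta=\eta'+\sum\beta_a$ with $\eta'\in\Xi$ and $\beta_a\in\Pi_\lambda$. By (\ref{eq:star}) and $W^\circ$-invariance, $(\eta,\eta')\leqslant1$. Since $(\eta,\eta)=2$, some $s_{\beta_a}$ lowers the height of $\eta$.

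{\it Step 2}. The algebra $\f_{\tilde\lambda}$ is defined by the quantum Serre relations \cite[33.1]{Lu4}. Therefore the part of (\ref{eq:quot}) of degree $1$ at $\infty$ is
$$\bigoplus_{\eta\in\Xi}\ee_\eta\cdot\Big(\f_\lambda\Big/\sum_{\beta\in\Pi_\lambda}\ee_\beta^{1+\langle\omega_\eta,\beta^\vee\rangle}\f_\lambda\Big).$$
Let $\mathfrak k$ be the derived Kac-Moody algebra with the Cartan matrix of $\Pi_\lambda$. By \cite[3.5.6 and Theorem 33.1.3]{Lu4}, the summand of $\eta$ has the same character as the irreducible $\mathfrak k$-module $L(\omega_\eta)$ with highest weight $\omega_\eta$. We grade this module by the weights of $\g(Q')$. Then the number of simples is
\begin{equation}\label{eq:number}
\sum_{\eta\in\Xi}\dim L(\omega_\eta)[\nu'].
\end{equation}

{\it Step 3}. We identify (\ref{eq:number}) with $\dim L^\a_{\omega'}[\nu']$. By Lemma \ref{Lem:roots}(3), $\a$ is generated by the Cartan subalgebra and the root vectors for $\pm\Pi_\lambda$. These vectors satisfy the Chevalley-Serre relations of $\mathfrak k$. Indeed, for distinct $\beta,\beta'\in\Pi_\lambda$, the vectors $\beta-\beta'$ and $\beta'+(1-(\beta,\beta')')\beta$ have square at least $4$, so they are not roots.

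For $\eta\in\Xi$, the extremal weight $\omega_\eta$ is dominant for $\Pi_\lambda$. So a vector of this weight generates an integrable highest weight $\mathfrak k$-module. This module is $L(\omega_\eta)$ by \cite[Corollary 10.4 and Lemma 9.10]{K}. These are irreducible $\a$-modules with distinct highest weights, so their sum is direct. By Step 1, the sum contains $L_{\omega'}[\kappa]$ for all $\kappa\in W^\circ\omega'$ with $\lambda\cdot(\kappa-\nu')\in\Z$. The remaining $\kappa\in W^\circ\omega'$ do not contribute to the weight $\nu'$.

This proves the formula in Theorem \ref{Thm:loops}. If $i\in J$ carries two or more loops, then no element of $\Phi_\lambda$ involves $i$, and so $L^\a_{\omega'}[\nu']=0$.

{\it Step 4}. Let $Q$ have no loops. We have shown that the source of $\CC_\lambda$ has dimension $\dim L_\omega^\a[\nu]$. By the lower bound of \cite{BL}, the image contains $L^\a_\omega[\nu]$. So $\CC_\lambda$ is an isomorphism onto this space, which proves Theorem \ref{Thm:count}.\qed

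\subsection{Proof of Theorem \ref{Thm:dim}}
Here the quiver has no loops. We first find the structure of $C_\beta$ as a $G_\beta$-module.

\begin{Lem}\label{Lem:mult}
Let $V$ be a finite dimensional $G_\beta$-module on which the scalars act with weight $\lambda\cdot\beta$. Then $\dim(C_\beta\otimes V)^{G_\beta}=\dim V$.
\end{Lem}
\begin{proof}
This is clear for $\beta=\alpha_i$. Fourier transforms only twist $C_\beta$ by a character. So, by Lemma \ref{Lem:roots}(1), it is enough to check that the statement is preserved by the equivalence in Lemma \ref{Lem:refl}.

Let $\mathcal C$ be the restriction of $C_\beta$ to the stack $\mathfrak X=R^\circ_\beta/G_\beta$. The module $C_\beta$ is the derived direct image of $\mathcal C$, so $(C_\beta\otimes V)^{G_\beta}=R\Gamma(\mathfrak X,\mathcal C\otimes V)$. Since $R^\circ_\beta$ is open in a vector space, every vector bundle on $\mathfrak X$ has a finite resolution by bundles that come from $G_\beta$-modules. So the lemma is equivalent to the following statement: for every vector bundle $\mathcal E$ of scalar weight $\lambda\cdot\beta$, the Euler characteristic of $R\Gamma(\mathfrak X,\mathcal C\otimes\mathcal E)$ is the rank of $\mathcal E$. This statement refers only to $\mathfrak X$ and $\mathcal C$, which are the same on both sides of the reflection.
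\end{proof}

Define $\mathsf d(M)=\dim M^G$ for $M\in\BB_{\tilde v}$. By Lemma \ref{Lem:adm}(4) and Theorem \ref{Thm:canon}, it remains to compute $\mathsf d$ on the monomials. These span $\f_{\tilde\lambda}[\tilde v]|_{t=-1}$ over $\Q$, which gives uniqueness.

Put $N=C_{\beta_1}\boxtimes\dots\boxtimes C_{\beta_k}$. At $t=-1$, the value of $\mathsf d$ on $\Ind_\xi N$ is the Euler characteristic of its invariants. For a $P$-module $X$, the invariants in $H^*(G/P,G\times_PX)$ are $H^*(\n,X)^L$. So, by (\ref{eq:Ind}), this value is the dimension of the $L$-invariants in the product of $N$ and the virtual module
\begin{equation}\label{eq:virt}
\textstyle(-1)^{\dim\n}\bigwedge_{-1}\n^*\otimes\bigwedge_{-1}\n\otimes S(U_{<0})\otimes\det R_{<0},
\end{equation}
where $\bigwedge_{-1}=\sum_i(-1)^i\bigwedge^i$. Let $(\C^\times)^k\subset L$ be the product of the scalar subgroups, with coordinates $z_a$. By Lemma \ref{Lem:mult}, the dimension we need is the coefficient of $\prod z_a^{\tilde\lambda\cdot\beta_a}$ in the character of (\ref{eq:virt}) under this torus.

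For $a<b$, the weight $z_a/z_b$ has multiplicity $\beta_a\cdot\beta_b$ in $\n$. The weight $z_b/z_a$ has multiplicity $\beta_a\cdot\beta_b-\chi(\beta_a,\beta_b)$ in $R_{<0}$, and multiplicity $2\beta_a\cdot\beta_b-(\beta_a,\beta_b)$ in $U_{<0}$. Hence the character of (\ref{eq:virt}) is (\ref{eq:series}).\qed

\end{document}
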